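# Fisher's law and the cluster-size scaling hypothesis for planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For critical site percolation on the triangular lattice we prove
$$P(|\mathcal C|=n)\sim \tfrac5{91}\,n^{-1}P(|\mathcal C|\ge n)=n^{-96/91+o(1)},$$
where $\mathcal C$ is the cluster of the origin. This establishes the Fisher exponent $\tau=187/91$ in its original, pointwise sense. We also prove the Fisher–Stauffer scaling hypothesis for $P_p(|\mathcal C|=n)$, uniformly in $p\in[0,1]$, with regularly varying normalisations. The proof is a multiscale version of the Penrose–Peres method for turning weak limit theorems into local ones.

## 1. Introduction

Consider site percolation with parameter $p$ on the triangular lattice, where $p_c=1/2$. Let $\mathcal C$ be the open cluster of the origin, and put
$$q_n(p)=P_p(|\mathcal C|=n),\qquad q_n=q_n(1/2).$$
The number of $n$-site clusters per site is $q_n(p)/n$. The scaling theory of percolation starts from the hypothesis
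$$q_n(p)/n\approx n^{-\tau}f\big((p-p_c)n^{\sigma}\big),$$
due to Fisher and Stauffer [F, St]; see also [Gr, Chapter 9]. The predicted planar values are $\tau=187/91$ and $\sigma=36/91$.

### Previous results

The best results I know concern sums of $q_n(p)$ over long ranges of $n$.

- Kesten's scaling relations [K] and the arm exponents of Lawler–Schramm–Werner and Smirnov–Werner [LSW, SW] give $P_{1/2}(|\mathcal C|\ge n)=n^{-5/91+o(1)}$. Kesten also determined the near-critical moments of $|\mathcal C|$ up to constants.
- Garban–Pete–Schramm [GPS1] and Camia–Conijn–Kiss [CCK] proved weak convergence of critical cluster masses. Near-critical limits of crossings and of loops are due to Garban–Pete–Schramm [GPS2] and Yao [Y].
- Van den Berg and Conijn [BC1, BC2], building on Járai [J], bounded the probability that the size of a large critical cluster lies in an interval of length proportional to that size.

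For individual $n$ there is Madras's ratio limit theorem for $q_{n+1}(p)/q_n(p)$ [M], which does not determine an exponent. Hara and Slade [HS] proved pointwise critical asymptotics in sufficiently high dimensions. To my knowledge, in the plane neither the pointwise exponent nor the scaling function was known to exist.

### New results

Let $\Lambda_r(z)=z+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$. Let $\theta_p(r)=P_p(0\leftrightarrow\partial\Lambda_r)$ and $\theta=\theta_{1/2}$. Let $\alpha_4(r)$ be the critical probability of four alternating arms from a site to distance $r$. Put
$$s(r)=r^2\theta(r),\qquad w(r)=\frac1{r^2\alpha_4(r)},\qquad R_y=\inf\{r\ge1:s(r)\ge y\}.$$
Then $R_n=n^{48/91+o(1)}$ and $w(R_n)=n^{-36/91+o(1)}$.

**Theorem 1 (Fisher's law).** There is $A\in(0,\infty)$ such that
$$q_n\sim\frac5{91}\,\frac{P_{1/2}(|\mathcal C|\ge n)}{n}\sim\frac{A}{R_n^{2}} .$$
In particular, $q_n$ is regularly varying with index $-96/91$. Moreover, with $\Delta q_n=q_{n+1}-q_n$, for every $k\ge1$,
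$$\frac{n^k\Delta^kq_n}{q_n}\longrightarrow(-1)^k\prod_{j=0}^{k-1}\Big(\frac{96}{91}+j\Big).$$
Hence $q_n$ is eventually decreasing and log-convex.

**Theorem 2 (scaling hypothesis).** There is a continuous function $f:\mathbb R\to(0,\infty)$ such that
$$\sup_{p\in[0,1]}\left|\frac{q_n(p)}{q_n}-f\Big(\frac{p-1/2}{w(R_n)}\Big)\right|\longrightarrow0 .$$
It satisfies $f(0)=1$, is real-analytic away from $0$, and decays faster than every power at $\pm\infty$.

**Corollary 3 (amplitude ratios).** For every integer $k\ge1$,
$$\lim_{\varepsilon\downarrow0}\frac{E_{1/2-\varepsilon}[|\mathcal C|^k]}{E_{1/2+\varepsilon}[|\mathcal C|^k;|\mathcal C|<\infty]}
=\frac{\int_0^\infty x^{k-96/91}f(-x^{36/91})\,dx}{\int_0^\infty x^{k-96/91}f(x^{36/91})\,dx}\in(0,\infty).$$

I do not remove the slowly varying factors from the normalisations. By Theorem 1, a pure power law for $q_n$ is equivalent to $\theta(r)\sim cr^{-5/48}$, which is a separate problem. I also do not prove that $f$ is analytic at $0$.

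### Method

Penrose and Peres [PP] obtain a local limit theorem from a central limit theorem by finding conditionally independent summands inside shielded boxes. For a critical cluster, microscopic boxes smooth the law only up to scale $\sqrt n$, whereas the size fluctuates on scale $n$.

We therefore use a different decomposition for each Fourier frequency $t$, with summands of size $1/|t|$. The shields are open circuits, as in [J, BC2]. The key estimate is that a cluster of size $n$ contains order $n|t|$ such summands, up to an exponentially small error (Section 3).

It follows that the rescaled probabilities $q_n(p)$ are values of a normal family of analytic functions (Section 4). A weak limit theorem (Section 5) then becomes a local one (Section 6). Section 7 proves that $f>0$.

## 2. Known results used

Sites are identified with hexagons, and $S\leftrightarrow S'$ means that $S$ and $S'$ are joined within the union of the open hexagons. Distances are in the $\ell^\infty$ norm. A circuit in an annulus is required to surround the inner square. We use the Harris and BK inequalities freely.

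**(P1) Regular variation** [GPS1, Proposition 4.9]; see also [BKN, Lemma 2.6]. For $a>0$, as $r\to\infty$,
$$\theta(ar)/\theta(r)\to a^{-5/48},\qquad \alpha_4(ar)/\alpha_4(r)\to a^{-5/4}.$$
So $s$, $w$ and $y\mapsto R_y$ are regularly varying with indices $91/48$, $-3/4$ and $48/91$, and $s(R_y)\sim y$. Potter's bounds give, for $1\le r\le r'$,
$$\theta(r)\le C\theta(r')(r'/r)^{1/8},\qquad c(r'/r)^{15/8}\le s(r')/s(r)\le(r'/r)^2. \tag{1}$$

Let $L(p)=\inf\{r\ge100:w(r)\le|p-1/2|\}$, with $L(1/2)=\infty$. By [K], this is comparable to the correlation length. Fix $K\ge1$, and call a scale $r$ *admissible* if $p\in[1/4,3/4]$ and $r\le KL(p)$. Constants may depend on $K$, but not on $p$ or the scale. Since $K$ is arbitrary, the estimates also apply to fixed multiples of admissible scales.

**(P2) Below the correlation length** [K; No; W, Lecture 6]. At admissible scales:

- The RSW crossing bounds hold for both colours.
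- The probability of six arms (open, open, closed, open, open, closed) from scale $r$ to scale $r'$ is at most $C(r/r')^{2+c}$.
- The probability of three arms (closed, open, closed) in a half-plane is at most $C(r/r')^{1+c}$.
- We have $\theta_p(r)\asymp\theta(r)$, and for $r\ge100$ Kesten's differential inequality gives
$$\big|\log(\theta_p(r)/\theta(r))\big|\le C|p-1/2|/w(r). \tag{2}$$

**(P3) Above the correlation length** [K; No, Section 7]. For $p\ne1/2$, $L=L(p)$, $r\ge L$ and integers $k\ge1$,
$$P_p(0\leftrightarrow\partial\Lambda_r,\ |\mathcal C|<\infty)\le C\theta(L)e^{-cr/L},\qquad E_p[|\mathcal C|^k;|\mathcal C|<\infty]\le C_k\theta(L)s(L)^k .$$

**(P4) The near-critical limit** [GPS2]. Encode a configuration by the set of quads (topological rectangles) that it crosses. This is a point of the compact metrisable space $\mathcal H$ of [SS]. In $\mathcal H$, crossing a given quad is a closed event, and crossing some member of an open set of quads is an open event.

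Call a sequence of pairs $(p,R)$ a *$\lambda$-sequence* if $R\to\infty$ and $(p-1/2)/w(R)\to\lambda\in\mathbb R$. Along a $\lambda$-sequence, the configuration rescaled by $1/R$ converges in law in $\mathcal H$.

In [GPS2] this is stated for one particular parametrisation $p=1/2+(\lambda+o(1))w(R)$. The choice is immaterial. By Russo's formula and Kesten's four-arm estimates, changing $p$ by $o(w(R))$ in the monotone coupling changes the crossing of a fixed polygonal quad with probability $o(1)$.

## 3. Independent summands at every scale

We drop $p$ from $P_p$ and $E_p$. The first lemma is a variant of the moment bounds of Kesten and Nguyen [Ng].

**Lemma 3.1.** Let $V_r=\#\{x\in\Lambda_r:x\leftrightarrow\partial\Lambda_{2r}\}$ and $W_r=|\mathcal C\cap\Lambda_r|$. For admissible $r\ge1$ and every $\beta>0$,
$$Ee^{\beta V_r/s(r)}\le C_\beta,\qquad E\big[e^{\beta W_r/s(r)}-1\big]\le C_\beta\theta(r).$$
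The first bound also holds for boxes with any centre.

*Proof.* Let $S$ be $\partial\Lambda_{2r}$ or $\{0\}$. For a set $X$ of sites in $\Lambda_r$, let $E_X$ be the event that each is connected to $S$. If $y\in\Lambda_r$ is at distance $d$ from $X\cup S$, then
$$P(E_{X\cup\{y\}})\le C\theta(d)P(E_X). \tag{3}$$
This is trivial for $d\le100$. Otherwise, let $E'$ be the event that $E_X$ holds after opening all hexagons meeting $\Lambda_{d/4}(y)$. By independence, the left side of (3) is at most $\theta_p(d/4)P(E')$. Together with an open circuit in $\Lambda_{2d/3}(y)\setminus\Lambda_{d/3}(y)$, the event $E'$ implies $E_X$. Harris and RSW give $P(E')\le CP(E_X)$, proving (3).

By (1), $\sum_{y\in\Lambda_r}\theta(d(y,X\cup S))^2\le C(|X|+1)r^2\theta(r)^2$. By Cauchy–Schwarz, the sum without the squares is at most $C\sqrt{|X|+1}\,s(r)$. Also $EV_r\le Cs(r)$, and $EW_r\le C\sum_{y\in\Lambda_r}\theta(|y|)^2\le C\theta(r)s(r)$. Induction gives
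$$EV_r^k\le(Cs(r))^k\sqrt{k!},\qquad EW_r^k\le\theta(r)(Cs(r))^k\sqrt{k!}.$$
Now sum the exponential series. ∎

### The decomposition

Fix an admissible $\rho\ge100$. For $u\in5\rho(\mathbb Z+\frac12)^2$, let $\Gamma_u$ be the outermost open circuit in $\Lambda_{2\rho}(u)\setminus\Lambda_\rho(u)$, if one exists. The boxes $\Lambda_{2\rho}(u)$ are disjoint, and they avoid both the origin and $\partial\Lambda_{5\rho}$.

For a deterministic circuit $\gamma$ in one of these annuli, let $X^\gamma$ be the number of sites strictly inside $\gamma$ that are connected to $\gamma$ when $\gamma$ is declared open.

Let $\mathcal F_\rho$ be generated by the circuits $\Gamma_u$ and the states of all sites not strictly inside one of them. Given $\mathcal F_\rho$, the interiors carry independent, unconditioned percolation. A path through an interior can be rerouted along its circuit. Therefore
$$|\mathcal C|=Y+\sum_{u\in J}X^{\Gamma_u},\qquad J=\{u:\Gamma_u\subset\mathcal C\}, \tag{4}$$
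where $Y$, $J$ and $\{|\mathcal C|<\infty\}$ are $\mathcal F_\rho$-measurable, and the summands are conditionally independent.

Call $\gamma$ *tame* if $Ee^{X^\gamma/s(\rho)}\le M$, where $M$ is chosen as follows. Cover $\Lambda_{2\rho}(u)$ by boundedly many boxes of radius $\rho/4$. Then $X^{\Gamma_u}$ is at most the sum of the corresponding variables $V_{\rho/4}$. By Lemma 3.1, Hölder and Markov, the probability that $\Gamma_u$ exists and is not tame is at most $C/M$.

Let $H_u$ be the event that

- $\Gamma_u$ exists and is tame;
- $\Lambda_\rho(u)\leftrightarrow\partial\Lambda_{40\rho}(u)$;
- there is an open circuit in $\Lambda_{40\rho}(u)\setminus\Lambda_{20\rho}(u)$.

Without the tameness requirement this has probability at least $c$, by Harris and RSW. Fix $M=M(K)$ so that $P(H_u)\ge c/2$. Finally, let $N_\rho$ be the number of tame circuits $\Gamma_u$ contained in $\mathcal C$.

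The next two lemmas adapt arguments of [J, BC2].

**Lemma 3.2.** There are $b\in(0,1)$ and scales $\rho_t\ge100$, for $0<|t|\le\pi$, with the following properties.

1. We have $s(\rho_t)\asymp1/|t|$. If $r\ge100$ and $s(r)\ge1/|t|$, then $\rho_t\le r$.
2. If $\rho_t$ is admissible and $\gamma$ is tame at scale $\rho_t$, then
$$|Ee^{-hX^\gamma}|\le1-b\qquad\text{for all }h\in\mathbb C\text{ with }|h-it|\le b|t|.$$

*Proof.* First consider any admissible $\rho$. Write $X=X^\gamma$ and $s=s(\rho)$, and let $X_0$ be the contribution to $X$ from $\Lambda_{\rho/2}(u)$. Then $EX_0\ge c\rho^2\theta_p(3\rho)\ge cs$.

Let $D$ be the event that $\Lambda_\rho(u)\setminus\Lambda_{\rho/2}(u)$ contains a closed circuit. On $D$ we have $X_0=0$. Since $X-X_0$ is increasing, Harris gives
$$\operatorname{Cov}(X,1_D)\le-P(D)\,EX_0\le-cs .$$
Hence $\operatorname{Var}X\ge cs^2$. If $\gamma$ is tame and $X'$ is an independent copy of $X$, then
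$$|Ee^{-itX}|^2=E\cos t(X-X')\le1-c(ts)^2+CM(ts)^4.$$
This is at most $1-c'(ts)^2$ when $|t|s\le a$, for a small constant $a\le1$.

For $|t|\le t_0$ put $\rho_t=R_{a/(2|t|)}$. If $t_0$ is small, then $\rho_t\ge100$ and $|t|s(\rho_t)\in[a/4,a]$. Thus $|Ee^{-itX}|\le1-c$.

For $t_0<|t|\le\pi$ put $\rho_t=100$. Compare the configuration with every interior site open to the one with a single site near $u$ closed. They give consecutive values of $X$, and each has probability at least $c$. Again $|Ee^{-itX}|\le1-c$.

Finally, when $|h-it|s\le1$, convexity and tameness give
$$|Ee^{-hX}-Ee^{-itX}|\le E[e^{|h-it|X}-1]\le M|h-it|s.$$
Take $b$ small. ∎

**Lemma 3.3.** Let $\rho\ge100$ be admissible. For any $r\ge\rho$ and any point $z$, the following holds with probability at least $1-Ce^{-cr/\rho}$.

Every open path from $\Lambda_r(z)$ to $\partial\Lambda_{2r}(z)$ is connected within $\Lambda_{3r}(z)$ to at least $cr/\rho$ tame circuits $\Gamma_u$ with $\Lambda_{2\rho}(u)\subset\Lambda_{3r}(z)\setminus\Lambda_r(z)$.

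*Proof.* We may assume $r\ge1000\rho$. Use coordinates centred at $z$. Such a path crosses one of four rectangles in the short direction. We treat horizontal crossings of $[r,2r]\times[-2r,2r]$; the other cases are the same.

Let $\gamma_1$ be the lowest open crossing, and $\gamma_{j+1}$ the lowest one strictly above $\gamma_j$. Every open crossing meets some $\gamma_j$. The expected number of the $\gamma_j$ is at most $Cr/\rho$. To see this, cover the left side by boxes of radius $\rho$, and apply RSW and BK to the annulus around each.

Condition on $\gamma_j=\gamma$. The sites above $\gamma$ in the band $(r,2r)\times\mathbb R$ are unconditioned. Keep them and resample all other sites, obtaining an unconditioned configuration $\tilde\omega$.

Choose at least $r/(400\rho)$ vertical strips of width $10\rho$, with centres $200\rho$ apart, at distance at least $100\rho$ from the sides of the band. In each strip, take a highest point $x$ of $\gamma$. There is a grid point $u$ with $|u-x|\le10\rho$ such that $\Lambda_{2\rho}(u)$ lies in the strip and strictly above $x$.

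Suppose $H_u$ holds in $\tilde\omega$. Its outer circuit surrounds $x$, so it meets $\gamma$. Hence an $\tilde\omega$-open path in $\Lambda_{41\rho}(u)$ joins $\Gamma_u$ to $\gamma$. Until it first hits $\gamma$, this path lies above $\gamma$. So the tame circuit $\Gamma_u$ is attached to $\gamma$ in the original configuration.

The events $H_u$ for different strips are independent. By Chernoff's bound, at least $cr/\rho$ of them occur, except with probability $e^{-cr/\rho}$. Summing over $j$ costs a factor $Cr/\rho$, which is absorbed by the exponential. ∎

We now show that the number of summands is proportional to the *volume* of the cluster.

**Lemma 3.4.** There is $c_0>0$ such that, for admissible $\rho\ge100$ and all $y\ge1$,
$$P\big(|\mathcal C|\ge ys(\rho),\ N_\rho\le c_0y\big)\le C\theta(\rho)e^{-c_0y}.$$

*Proof.* For bounded $y$ it suffices that
$$P(|\mathcal C|\ge s(\rho))\le\theta_p(\rho)+EW_\rho/s(\rho)\le C\theta(\rho).$$
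So assume that $y$ is large.

Let $r=A_0\rho$, with $A_0$ a large constant. Consider the cells $\Lambda_r(v)$ for $v\in2r\mathbb Z^2$. Call a cell *bad* if the event of Lemma 3.3 fails at $z=v$. This has probability at most $\eta=Ce^{-cA_0}$. Call a cell *far* if $|v|\ge6r$. All but 25 cells are far.

The configuration in the union of the boxes $\Lambda_{3r}(v)$ with $v$ far is independent of $\{0\leftrightarrow\partial\Lambda_r\}$. The cells split into 16 classes, within each of which these boxes carry independent configurations.

Let $\mathcal A$ be the set of cells met by the hexagons of $\mathcal C$. It is connected, allowing diagonal adjacency, and contains the central cell. There are at most $C_1^m$ such sets of size at most $m$, with $C_1$ absolute. Let $m\ge100$.

*Case 1: $|\mathcal A|\ge m$.* Then $0\leftrightarrow\partial\Lambda_r$. Choose a connected subset of $\mathcal A$ of size $m$ containing the central cell. Each of its far cells that is not bad supplies a tame circuit in $\mathcal C$, and each circuit is supplied at most 16 times.

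If $N_\rho<m/64$, at least $m/2$ far cells of the subset are therefore bad. At least $m/32$ of these lie in one class. So
$$P(|\mathcal A|\ge m,\ N_\rho<m/64)\le\theta_p(r)(2C_1)^m\eta^{m/32}\le C\theta(\rho)e^{-m},$$
once $A_0$ is fixed large enough.

*Case 2: $|\mathcal A|<m$.* Let $V(v)$ be the variable $V_r$ centred at $v$. Then
$$|\mathcal C|\le W_{5r}+\sum_{v\in\mathcal A,\ v\text{ far}}V(v).$$
By Lemma 3.1, $P(W_{5r}\ge ys(\rho)/2)\le C\theta(\rho)e^{-y}$.

For a fixed set of at most $m$ cells, Hölder's inequality over the 16 classes gives $E\exp(\sum V(v)/s(\rho))\le C^m$. If the sum over the far cells of $\mathcal A$ is nonzero, then $0\leftrightarrow\partial\Lambda_r$. By independence and a union bound, the probability that $|\mathcal A|<m$ and this sum is at least $ys(\rho)/2$ is at most $\theta_p(r)C_2^me^{-y/2}$.

Take $m=\lfloor y/(4\log C_2)\rfloor$ and $c_0$ small. ∎

## 4. Analytic interpolation

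For $\operatorname{Re}h\ge0$ let $G(h)=\sum_{n\ge0}q_n(p)e^{-hn}$.

**Proposition 4.1.** There is $c_1>0$ such that the following holds for every admissible $R\ge100$.

(a) There is an entire function $\Phi_{p,R}$ with
$$\Phi_{p,R}(n/s(R))=R^2q_n(p)\qquad(n\ge1).$$
These functions are bounded on each compact subset of $\Sigma=\{x:|\operatorname{Im}x|<c_1\operatorname{Re}x\}$, uniformly in $p$ and $R$.

(b) For $k\ge1$ and $1/s(R)\le|t|\le\pi$,
$$\Big|\frac{d^k}{dt^k}G(it)\Big|\le C_k\,\theta(R)\,(|t|s(R))^{1/15}|t|^{-k}.$$

*Proof.* Fix $t$ with $1/s(R)\le|t|\le\pi$. Put $\rho=\rho_t\le R$ and $s=s(\rho)$. On $\{|\mathcal C|<\infty\}$, (4) gives
$$\Psi(h):=E[e^{-h|\mathcal C|}\mid\mathcal F_\rho]=e^{-hY}\prod_{u\in J}E[e^{-hX^{\Gamma_u}}\mid\mathcal F_\rho].$$
This is an entire function of $h$, and $G(h)=E[\Psi(h);|\mathcal C|<\infty]$ for $\operatorname{Re}h\ge0$.

Suppose $|h-it|\le b|t|$ and $|\operatorname{Re}h|\le\beta/s$. Each tame factor has modulus at most $1-b$, by Lemma 3.2. Every other factor is bounded in modulus by its value at $-\beta/s$. Hence
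$$|\Psi(h)|\le(1-b)^{N_\rho}\,\Psi(-\beta/s). \tag{5}$$

The event $D=\{0\leftrightarrow\partial\Lambda_{5\rho}\}$ belongs to $\mathcal F_\rho$. The integral of the right side of (5) over $D\cap\{|\mathcal C|<\infty\}$ equals
$$E\big[(1-b)^{N_\rho}e^{\beta|\mathcal C|/s};D,|\mathcal C|<\infty\big].$$
Split according to $j=\lfloor|\mathcal C|/s\rfloor$. By Lemma 3.4, this expectation is at most
$$\sum_{j\ge0}e^{\beta(j+1)}\Big((1-b)^{c_0j}P(D)+C\theta(\rho)e^{-c_0j}\Big)\le C\theta(\rho),$$
provided $\beta$ is a small enough constant.

On $D^c$ we have $|\mathcal C|=W_{5\rho}$. Since $|h|s\le C$, Lemma 3.1 gives
$$|E[\Psi(h);D^c]-1|\le P(D)+E[e^{|h|W_{5\rho}}-1]\le C\theta(\rho).$$

By dominated convergence, $E[\Psi(h);|\mathcal C|<\infty]$ continues $G$ analytically to the disc $|h-it|<2c_1|t|$, for a small constant $c_1$. On this disc, by (1),
$$|G(h)-1|\le C\theta(\rho_t)\le C\theta(R)(|t|s(R))^{1/15}. \tag{6}$$
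The continuations for different $t$ agree, because any overlap of two discs is convex and meets the right half-plane. Cauchy's estimate now gives (b).

For $n\ge1$, Fourier inversion gives
$$q_n(p)=\frac1{2\pi i}\int_{-i\pi}^{i\pi}e^{hn}(G(h)-1)\,dh .$$
Move the parts of the contour with $|t|\ge1/s(R)$ from $h=it$ to $h=-c_1|t|+it$. The horizontal segments at heights $\pm\pi$ cancel by periodicity. The remaining contour $\mathcal L$ consists of the central vertical segment, two horizontal segments of length $c_1/s(R)$, and two slanted segments. Define
$$\Phi_{p,R}(x)=\frac{R^2}{2\pi i}\int_{\mathcal L}e^{hs(R)x}(G(h)-1)\,dh .$$

On the central segment, $|G(it)-1|\le2\theta_p(R)+|t|EW_R\le C\theta(R)$. Elsewhere we have (6). Substituting $\zeta=hs(R)$ and using $R^2\theta(R)=s(R)$, we get
$$|\Phi_{p,R}(x)|\le Ce^{C|x|}+C\int_1^\infty v^{1/15}\exp\big(-v(c_1\operatorname{Re}x-|\operatorname{Im}x|)\big)\,dv .$$
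This proves (a). ∎

## 5. The weak limit

In this section all limits are along a $\lambda$-sequence. Interleaving two $\lambda$-sequences gives another, so the limits do not depend on the sequence.

We first pass from quad crossings to connection events. Related arguments appear in [GPS1, CCK]. Call $(S,S')$ a *basic pair* if $S$ is a closed square, and $S'$ is the complement of an open square, possibly together with one further closed square. The squares are axis-parallel, and these two or three sets are disjoint.

**Lemma 5.1.** For finitely many basic pairs, the joint law of the events $\{RS\leftrightarrow RS'\}$ converges. The limit is unchanged if the squares are perturbed by $o(1)$.

*Proof.* Work on the lattice of mesh $1/R$. Write $S^{\eta}$ and $S^{-\eta}$ for $S$ enlarged and shrunk by $\eta$.

*Step 1: stability.* We claim that
$$\lim_{\eta\to0}\limsup_R P\big(S^\eta\leftrightarrow S'^{\,\eta},\ S^{-\eta}\nleftrightarrow S'^{\,-\eta}\big)=0. \tag{7}$$
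On this event, a cluster of diameter at least $c$ comes within $2\eta$ of one of the shrunken sets without meeting it. The probability that this happens within $2\delta$ of a corner is $O(\delta^c)$, by RSW. Elsewhere it forces three arms in a half-plane, from scale $C\eta$ to scale $\delta$, at one of $O(1/\eta)$ locations. By (P2), this has probability $O(\eta^{-1}(\eta/\delta)^{1+c})$. Let $\eta\to0$ and then $\delta\to0$.

*Step 2: a path without large near-loops.* Fix a small $\eta$, put $\zeta=\eta/100$, and let $\xi\ll\zeta$. Let $\mathcal B$ be the event that the six arms of (P2) occur from scale $3\xi$ to scale $\zeta$ around some point of the bounded complement of $S'$. Then $P(\mathcal B)\le C\xi^{-2}(\xi/\zeta)^{2+c}$, which tends to $0$ with $\xi$.

Suppose $S\leftrightarrow S'$ and $\mathcal B$ fails. Choose an open path $\gamma$ from $S$ to $S'$ that can be cut into the fewest consecutive pieces of diameter at most $2\zeta$. Erasing loops does not increase this number. So we may take $\gamma$ self-avoiding and stopped on reaching $S'$.

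We claim there are no $x,y\in\gamma$, at distance at least $\eta/2$ from $S\cup S'$, with
$$|x-y|\le3\xi\quad\text{and}\quad\operatorname{diam}\gamma[x,y]\ge20\zeta .$$
If such $x$ and $y$ were connected within $\Lambda_\zeta(x)$, that shortcut would reduce the number of pieces. So they lie in distinct clusters of this box. Each of these clusters contains two disjoint arms of $\gamma$, and two closed arms separate the clusters. Thus $\mathcal B$ occurs, a contradiction.

*Step 3: a quad around the path.* Tile the plane by regular hexagons of diameter $\xi$. Let $T$ and $T'$ be the unions of the tiles meeting $S^\eta$ and $S'^{\,\eta}$. View $\gamma$ as a polygonal arc, and take a subarc $\gamma'$ from $T$ to $T'$ whose interior avoids both. Let $Q$ be the union of the tiles meeting that interior.

We claim that no tile of $T\cup T'$ lies in a hole of $Q$. Otherwise some point $a\in S\cup S'$ lies in the same hole, so a cycle of tiles of $Q$ surrounds $a$. Choose a point $x_i\in\gamma'$ in each of these tiles. The closed polygon through the $x_i$ winds around $a$. The concatenation of the arcs $\gamma[x_i,x_{i+1}]$ does not, since it lies in a simple arc. So one of these arcs, closed up by its chord, winds around $a$. That arc has diameter at least $\eta$, contradicting Step 2.

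Filling the holes of $Q$ therefore gives a Jordan polygon, which $\gamma'$ crosses from a boundary edge in $T$ to a boundary edge in $T'$. This quad belongs to a finite family that does not depend on $R$.

*Step 4: conclusion.* Crossing some quad in this finite family is a closed event in $\mathcal H$. It is contained in the open event that some crossed quad has its two marked sides in the interiors of $S^{2\eta}$ and $S'^{\,2\eta}$. By Urysohn's lemma there is a continuous $\varphi:\mathcal H\to[0,1]$ such that, off $\mathcal B$,
$$1\{S\leftrightarrow S'\}\le\varphi\le1\{S^{2\eta}\leftrightarrow S'^{\,2\eta}\}.$$
By (7), $\limsup_R E|\varphi-1\{S\leftrightarrow S'\}|$ can be made arbitrarily small. Apply (P4) to products of such functions. The assertion about perturbations also follows from (7). ∎

The next proof uses a standard one-arm coupling. At criticality, see [GPS1] and Camia [Ca].

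**Lemma 5.2.** Fix $U>0$ and $k\ge1$. Let $z_0=0,z_1,\dots,z_k$ be sites such that the points $z_j/R$ converge to distinct interior points of $\Lambda_U$. Let
$$F_z=\{0\leftrightarrow z_j\text{ for all }j,\ \ 0\nleftrightarrow\partial\Lambda_{UR}\}.$$
Then $P(F_z)/\theta(R)^{k+1}$ converges to a finite limit.

*Proof.* Take $0<\varepsilon<\delta$ so small that the boxes $\Lambda_{2\delta R}(z_j)$ are disjoint and lie in $\Lambda_{UR}$. Put $Q_j=\Lambda_{\varepsilon R}(z_j)$ and
$$F'=\bigcap_{j\ge1}\{Q_0\leftrightarrow Q_j\cup\partial\Lambda_{UR}\}\ \setminus\ \{Q_0\leftrightarrow\partial\Lambda_{UR}\}.$$

In each box $\Lambda_{\delta R}(z_j)$ we couple three configurations:

- $\omega^0$, unconditioned;
- $\omega$, conditioned on $z_j\leftrightarrow\partial\Lambda_{\delta R}(z_j)$;
- $\omega'$, conditioned on $Q_j\leftrightarrow\partial\Lambda_{\delta R}(z_j)$.

Reveal sites one at a time, using common uniform variables. By Harris, every revealed site that is open in $\omega^0$ is open in $\omega$ and $\omega'$.

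Reveal $Q_j$, the $\omega^0$-closed clusters adjacent to it, their neighbours, and all enclosed sites. By RSW, with probability at least $1-C(\varepsilon/\delta)^c$ this stops inside the box. It then stops at a connected open set $\Gamma^j$ surrounding $Q_j$. Outside the revealed region, both $\omega$ and $\omega'$ have the law of percolation conditioned on $\Gamma^j\leftrightarrow\partial\Lambda_{\delta R}(z_j)$. Make them equal there. Outside all the boxes, give them the same unconditioned configuration.

Suppose this succeeds for every $j$. Then $F_z$ for $\omega$ and $F'$ for $\omega'$ both say that the sets $\Gamma^j$ are connected to one another and not to $\partial\Lambda_{UR}$. This depends only on the common part of the configurations. Hence
$$\left|\frac{P(F_z)}{\theta_p(\delta R)^{k+1}}-\frac{P(F')}{P(\Lambda_{\varepsilon R}\leftrightarrow\partial\Lambda_{\delta R})^{k+1}}\right|\le C_k(\varepsilon/\delta)^c .$$
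The second ratio converges, by Lemma 5.1 and RSW. Since $\varepsilon$ is arbitrary, so does the first.

By (P1) and (2), all limit points of $\theta_p(\delta R)/\theta(R)$ are within a factor $\exp(C\delta^{3/4})$ of $\delta^{-5/48}$. So the limit points of $P(F_z)/\theta(R)^{k+1}$ are finite and within a factor $\exp(C_k\delta^{3/4})$ of one another. Let $\delta\to0$. ∎

**Proposition 5.3.** The measures
$$\nu_{p,R}=\theta(R)^{-1}\sum_{n\ge1}q_n(p)\,\delta_{n/s(R)}$$
converge vaguely on $(0,\infty)$ to a nonzero measure $\nu_\lambda$.

*Proof.* Let $\nu^U$ be the part of $\nu_{p,R}$ coming from $\{0\nleftrightarrow\partial\Lambda_{UR}\}$. For $k\ge1$,
$$\int x^k\,d\nu^U=R^{-2k}\sum_{z_1,\dots,z_k\in\Lambda_{UR}}\frac{P(F_z)}{\theta(R)^{k+1}}. \tag{8}$$
When $z_0,\dots,z_k$ are $\delta R$-separated, the summand is at most $(\theta_p(\delta R/3)/\theta(R))^{k+1}$, which is bounded. So this part of (8) converges, by Lemma 5.2 and bounded convergence.

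For the other terms, translate one point of a close pair to the origin. Their total is at most
$$C_k\frac{E[W_{\delta R}W_{2UR}^{k-1}]}{\theta(R)s(R)^k}\le C_{k,U}\,\delta^2\Big(\frac{\theta(\delta R)}{\theta(R)}\Big)^{2}\le C_{k,U}\,\delta^{7/4}.$$
Here we used Lemma 3.1, Cauchy–Schwarz when $k\ge2$, and (1). So (8) converges for every $k\ge1$.

By Lemma 3.1, the limiting moments satisfy Carleman's condition. Hence the finite measures $x\,\nu^U(dx)$ converge weakly on $[0,\infty)$, together with all their moments.

The mass of $\nu_{p,R}-\nu^U$ is $P(0\leftrightarrow\partial\Lambda_{UR},|\mathcal C|<\infty)/\theta(R)$. For $\lambda\le0$, its limit superior is at most $U^{-5/48}$, by monotonicity and (2). For $\lambda>0$ we have $L(p)\asymp R$, so (P3) bounds it by $Ce^{-cU}$ for large $U$. Letting $U\to\infty$ proves vague convergence.

To see that the limit is nonzero, take $z_1,z_2\in\Lambda_R$. Connect each of $0,z_1,z_2$ to $\partial\Lambda_{2R}$. Require also an open circuit in $\Lambda_{2R}\setminus\Lambda_R$ and a closed circuit in $\Lambda_{4R}\setminus\Lambda_{3R}$. This has probability at least $c\theta(R)^3$, so $\int x^2d\nu^5\ge c$. Thus the limit of $x\,\nu^5(dx)$ is not concentrated at $0$. ∎

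## 6. Proofs of the main results

Along a $\lambda$-sequence, $R$ is eventually admissible for some fixed $K$. By Proposition 4.1 and Montel's theorem, the functions $\Phi_{p,R}$ form a normal family on $\Sigma$. For $\varphi\in C_c(0,\infty)$,
$$\int\varphi\,d\nu_{p,R}=\frac1{s(R)}\sum_n(\varphi\,\Phi_{p,R})\big(n/s(R)\big).$$
So every subsequential limit restricts to a density of $\nu_\lambda$. By the identity theorem, $\Phi_{p,R}$ converges locally uniformly on $\Sigma$ to an analytic function $g_\lambda\not\equiv0$. In particular,
$$R^2q_n(p)\to g_\lambda(x)\qquad\text{whenever }n/s(R)\to x>0. \tag{9}$$

Put $F(\lambda)=g_\lambda(1)$. Replacing $R$ by $aR$ turns a $\lambda$-sequence into a $\lambda a^{3/4}$-sequence, and $s(aR)\sim a^{91/48}s(R)$. Comparing the two instances of (9) gives
$$g_\lambda(x)=x^{-96/91}F(\lambda x^{36/91}). \tag{10}$$
Taking $\lambda=0$ shows that $A:=F(0)>0$. Taking $\lambda=\pm1$ shows that $F$ is real-analytic away from $0$.

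**Proof of Theorem 1.** Take $p=1/2$ and $R=R_n$ in (9). This gives $q_n\sim AR_n^{-2}$, which is regularly varying with index $-96/91$. There is no infinite cluster at $p=1/2$, so Karamata's theorem gives $P_{1/2}(|\mathcal C|\ge n)\sim\frac{91}{5}nq_n$.

The quantity $R_n^2s(R_n)^k\Delta^kq_n$ is an average of $\Phi_{1/2,R_n}^{(k)}$ over an interval shrinking to $1$. It therefore converges to the $k$th derivative of $Ax^{-96/91}$ at $x=1$, which gives the stated limit. Log-convexity follows from $q_nq_{n+2}-q_{n+1}^2=q_n\Delta^2q_n-(\Delta q_n)^2$. ∎

**Proof of Theorem 2, except positivity.** Let $F_n(\lambda)=R_n^2\,q_n(\frac12+\lambda w(R_n))$. By (9), $F_{n_j}(\lambda_j)\to F(\lambda)$ whenever $n_j\to\infty$ and $\lambda_j\to\lambda$. This implies that $F$ is continuous and that $F_n\to F$ locally uniformly.

To treat large $|\lambda|$, we show that for $p\ne1/2$, $L=L(p)$ and $k\ge2$,
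$$q_n(p)\le C_kL^{-2}\big(s(L)/n\big)^k. \tag{11}$$
If $p\notin[1/4,3/4]$, then $L$ is bounded and (11) follows from (P3). Otherwise, integrate by parts in the Fourier inversion formula:
$$n^kq_n(p)\le\int_{-\pi}^{\pi}\Big|\frac{d^k}{dt^k}G(it)\Big|\,dt\le C_k\theta(L)s(L)^{k-1}.$$
Here we used (P3) for $|t|\le1/s(L)$, and Proposition 4.1(b) with $R=L$ and $K=1$ for the remaining $t$. This is (11).

Now let $n$ be large, and suppose $\lambda=(p-\frac12)/w(R_n)$ satisfies $|\lambda|\ge1$. Then $L\le R_n$, and Potter's bound gives $|\lambda|\le Cw(L)/w(R_n)\le CR_n/L$. By (1) and (11), $F_n(\lambda)\le C_k(R_n/L)^{2-15k/8}$. So $F_n(\lambda)\le C_j|\lambda|^{-j}$ for every $j$.

The same bound holds for $F$, and the convergence is therefore uniform over all $p\in[0,1]$. Put $f=F/A$. ∎

**Proof of Corollary 3.** Let $L=L(\frac12\pm\varepsilon)$ and $m=\lfloor s(L)\rfloor$. Since $w(L)\sim\varepsilon$, Theorems 1 and 2 give
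$$q_{\lceil xm\rceil}(\tfrac12\pm\varepsilon)/q_m\to x^{-96/91}f(\pm x^{36/91})\qquad(x>0).$$
For $x\le1$ this ratio is at most $Cx^{-3/2}$, by the bound $q_n(p)\le Cq_n$ and Potter's bound. For $x\ge1$ it is at most $C_jx^{-j}$, by (11) and $q_m\asymp L^{-2}$. Dominated convergence yields
$$E_{1/2\pm\varepsilon}[|\mathcal C|^k;|\mathcal C|<\infty]\sim m^{k+1}q_m\int_0^\infty x^{k-96/91}f(\pm x^{36/91})\,dx .$$
Both integrals are finite and positive. Divide. ∎

## 7. Positivity of the scaling function

We use (4) once more. Some summands will steer the cluster size close to a target, in the spirit of [BC1]. The others will hit the target exactly.

**Lemma 7.1.** There are $B,\delta,c>0$ with the following property. Let $\rho$ be admissible and large, $s=s(\rho)$, and $X=X^\gamma$ with $\gamma$ tame.

(a) There is an integer interval of length $\lfloor\delta s\rfloor$, contained in $[0,Bs]$, on which $P(X=j)\ge c/s$.

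(b) For every $T>0$ there are $T'>T$ and $c_T>0$ such that $P(Ts\le X\le T's)\ge c_T$, provided $\rho$ is large in terms of $T$.

*Proof.* (a) Let $u$ be the centre of the annulus containing $\gamma$. Put $r=\rho/4$ and $D=\{\Lambda_r(u)\leftrightarrow\gamma\}$. By RSW, $P(D)\ge c$.

For $1/s(r)\le|t|\le\pi$, use the circuits at scale $\rho_t\le r$ whose boxes lie in $\Lambda_{3r}(u)\setminus\Lambda_r(u)$. Condition on these circuits and on all sites not strictly inside them. Then $D$ is measurable, and $X$ decomposes as in (4). Lemmas 3.2 and 3.3, together with (1), give
$$|E[e^{-itX};D]|\le(1-b)^{cr/\rho_t}+Ce^{-cr/\rho_t}\le C\exp\big(-c\sqrt{|t|s}\big).$$
The final bound is trivial for smaller $|t|$. By Fourier inversion,
$$|P(X=j+1,D)-P(X=j,D)|\le C/s^2\qquad\text{for all }j.$$
By tameness, $P(X\le Bs/2,\,D)\ge c$ for large $B$. So $P(X=j,D)\ge c/s$ for some $j\le Bs/2$. The last display extends this lower bound to an interval of length $\lfloor\delta s\rfloor$.

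(b) Let $D_\eta$ be the event that, for every $x\in\Lambda_{\rho/2}(u)$, some open circuit in $\Lambda_{\eta\rho}(x)$ surrounds $x$ and is connected to $\gamma$. A grid of RSW crossings gives $P(D_\eta)\ge c_\eta$. By Harris and (P1),
$$E[X;D_\eta]\ge c\rho^2\theta_p(\eta\rho)P(D_\eta)\ge2Ts\,P(D_\eta),$$
for $\eta=\eta(T)$ small and $\rho$ large. Thus $E[X;X\ge Ts]\ge c_\eta Ts$. By tameness, $E[X;X>T's]\le c_\eta Ts/2$ for large $T'$. Hence $P(Ts\le X\le T's)\ge c_\eta T/(2T')$. ∎

**Proof that $F(\lambda)>0$.** Take $R=R_n$ and $p=\frac12+\lambda w(R)$. Since $F$ is continuous and $F(0)>0$, (10) shows that $g_\lambda(x)>0$ for small $x$. So there is $x_0\in(0,1/2)$ such that, for large $n$,
$$P(x_0n\le|\mathcal C|\le n/2)\ge c\theta(R).$$

Set $\kappa=\min\{c_0x_0/2,\,1/(4B)\}$ and $T=2/\kappa$, and take $T'$ from Lemma 7.1. For a small fixed $\varepsilon>0$ put
$$\rho=\varepsilon R,\qquad s=s(\rho),\qquad k=\lfloor\kappa n/s\rfloor,\qquad\ell=\lfloor\delta s\rfloor.$$
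We have $n/s\to\varepsilon^{-91/48}$ and $\theta(\rho)/\theta(R)\to\varepsilon^{-5/48}$. Apply Lemma 3.4 with $y=x_0n/s$. We can then fix $\varepsilon$ so small that, for large $n$,
$$P(|\mathcal C|\le n/2,\ N_\rho\ge2k)\ge c\theta(R)\qquad\text{and}\qquad T's\le k\ell/4. \tag{12}$$
From now on constants may depend on $\varepsilon$. Note that $k$ stays bounded.

On $\{N_\rho\ge2k\}$, select the first $2k$ tame circuits in $\mathcal C$, in a fixed order. Let $X_1,\dots,X_{2k}$ be their summands. Condition on $\mathcal F_\rho$ and on the interiors of all the other circuits. The $X_i$ are then independent, and $Y'=|\mathcal C|-\sum_iX_i$ is determined. By (12), the event $\{N_\rho\ge2k,\ Y'\le n/2\}$ has probability at least $c\theta(R)$. It therefore suffices to prove that, under this conditioning,
$$P\Big(\sum_{i\le2k}X_i=j\Big)\ge c/s\qquad\text{for all integers }j\in[n/2,n]. \tag{13}$$
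Indeed, (13) gives $q_n(p)\ge c\theta(R)/s\ge cR^{-2}$, so $F(\lambda)>0$.

For $i\le k$, let $m_i$ be the midpoint of the interval given by Lemma 7.1(a). Then $m=\sum_{i\le k}m_i\le kBs\le n/4$. Hence $\mu=(j-m)/k$ lies in $[Bs,Ts]$.

Reveal $X_{k+1},\dots,X_{2k}$ in turn. If the sum of the first $i$ of them is at most $i\mu$, require the next to lie in $[Ts,T's]$. Otherwise require it to lie in $[0,Bs]$. By Lemma 7.1, all these requirements are met with probability at least $c^k$. In that case the partial sums stay within $T's$ of $i\mu$.

It remains to make $X_1+\dots+X_k$ equal to a given integer $m+d$, where $|d|\le T's\le k\ell/4$. For $i<k$, require
$$|X_i-m_i-d/k|\le\ell/(4k).$$
Each requirement has probability at least $c$, by Lemma 7.1(a). The integer value then needed for $X_k$ is within $\ell/2$ of $m_k$, so it has probability at least $c/s$. This proves (13) and completes the proof of Theorem 2. ∎
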